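\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\dist}{\operatorname{dist}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[White noise coming from nowhere]{White Noise Coming from Nowhere:\\ the Crushed Ice Problem beyond Homogenisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Dirichlet Laplacian on a bounded domain in $\R^3$ from which balls of radius $a$ have been removed around the points of a Poisson process of intensity $n$. Classical homogenisation treats $n\sim a^{-1}$ and replaces the holes by the ``strange term'' $4\pi an$. We prove that if $4\pi a\sqrt n\to\sigma$, then the operator, shifted by a deterministic constant, converges in law in the norm-resolvent sense to the renormalised Anderson Hamiltonian $-\Delta+\sigma\xi$, where $\xi$ is white noise. Eigenvalues and heat semigroups converge as well.

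Thus a constant describes the bottom of the spectrum in the whole range $n\ll a^{-2}$, and at $n\sim a^{-2}$ a singular random potential takes over.
\end{abstract}

\section{Introduction}
Let $\Om\subset\R^3$ be a bounded domain. Scatter points according to a Poisson process of large intensity $n$, cut out a ball of small radius $a$ around each, and consider the Dirichlet Laplacian on what remains. A small hole acts roughly like a point mass whose weight is its capacity $4\pi a$. One therefore expects an effective potential with mean $4\pi an$ and fluctuations of size $4\pi a\sqrt n$. The mean is of order one when $n\sim a^{-1}$. The fluctuations reach order one only when $n\sim a^{-2}$, which is the Boltzmann--Grad scaling of kinetic theory. Our question is which operator governs the low spectrum in this second regime.

The first regime is the classical crushed ice problem. There the limit is $-\Delta+\mu$ with a constant $\mu$ \cite{MK,Kac,RT,PV}, the \emph{strange term} of Cioranescu and Murat \cite{CM}; see \cite{GHV} for very general random holes. For periodic holes, convergence in the norm-resolvent sense was proved in \cite{CDR,KP}. R\"osler \cite{Ros}, whose article is our starting point, established it for thin perforated domains and showed that $\mu$ can enter the vertex conditions of a limiting quantum graph. For random holes, Figari, Orlandi and Teta \cite{FOT} found the Gaussian fluctuations around the limit (see also \cite{HJ}). Ozawa \cite{Oz} carried the central limit theorem for eigenvalues to $n=a^{-\beta}$ with $\beta$ slightly larger than $1$. In all these results the limit operator is deterministic. At the other extreme, holes of fixed size and density in a large box lead to Lifshitz tails and localised ground states \cite{Szn}.

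The Anderson Hamiltonian $-\Delta+\xi$ with white noise $\xi$ has been studied separately. In two and three dimensions it exists only after renormalisation, and it was constructed with the tools of singular stochastic PDE in \cite{AC,Lab,GUZ,MZ}. The planar model is known to be a scaling limit of lattice models with weak random potentials \cite{MP}.

We show that the three-dimensional Anderson Hamiltonian is the limit of the crushed ice problem at $n\sim a^{-2}$. To our knowledge, no limit operator had been identified in this regime. Several features set it apart from the works above. The strange term is of size $a^{-1}$, while the spectrum has to be resolved to accuracy $o(1)$. The holes are not a weak potential: about $a^{-1}$ pairs of them overlap, and together these pairs shift the spectrum by an amount of order one. Finally, the limit itself needs infinite renormalisation.

Our proof avoids perturbation series. On a small torus we encode the operator in the logarithm $W$ of its ground state, in the spirit of the exponential transformation of \cite{HL}. Translation invariance makes the increments of $W$ centred, whatever the divergent constants are. Their fluctuations are controlled by the effect of one additional hole, and to leading order this effect is a Lipschitz function of $W$ itself. The same function appears when the holes are replaced by smooth bumps, and this forces the two ground states to be close. The use of a Poincar\'e inequality in probability comes from stochastic homogenisation \cite{GO}; it was brought to renormalisation and universality in \cite{LOTT,HS,Tem}. Our deterministic estimates adapt the extension method of \cite{CSJP} and the idea of large-scale regularity \cite{AL}.

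Sections \ref{sec:setting} and \ref{sec:main} contain the setting and the results. Section \ref{sec:torus} provides deterministic estimates on a perforated torus, and Section \ref{sec:one} computes the effect of one hole. Section \ref{sec:prob} compares the ground states. Sections \ref{sec:norm} and \ref{sec:spec} deduce the convergence of resolvents and spectra in $\Om$.

\section{Geometric setting}\label{sec:setting}
Let $\Om\subset\R^3$ be a bounded Lipschitz domain. For $a>0$ let $\eta_a$ be a Poisson process on $\R^3$ of intensity $n=n_a$, and assume that
\begin{equation}\label{scaling}
4\pi a\sqrt{n}\to\sigma\in[0,\infty)\qquad\text{as }a\to0.
\end{equation}
We denote by $A_a$ the Dirichlet Laplacian $-\Delta$ on
\[
\Om_a^{\mathrm p}:=\Om\setminus\bigcup_{y\in\eta_a}\overline{B_a(y)}.
\]
Functions, resolvents and semigroups are always extended by zero into the holes. The centred density of capacity is
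\[
\xi_a:=4\pi a\Big(\sum_{y\in\eta_a}\delta_y-n\,dx\Big).
\]
Its characteristic functional is $\exp\big(n\int(e^{4\pi iaf}-1-4\pi iaf)\big)$, and its second moments are bounded in $H^{-s}_{\rm loc}$ for $s>3/2$. Hence $\xi_a\to\sigma\xi$ in law in $H^{-2}_{\rm loc}(\R^3)$, where $\xi$ is standard white noise.

Fix a smooth radial probability density $\rho$ which is positive in the open unit ball and zero outside, and put $\rho_\delta=\delta^{-3}\rho(\cdot/\delta)$. The limit operator is defined by the following result, due to Labb\'e \cite{Lab} for cubes and to Matsuda and van Zuijlen \cite{MZ} for general bounded domains.

\begin{theorem}[\cite{Lab,MZ}]\label{AH}
There are constants $c_\delta$, depending only on $\sigma$ and $\rho$, such that the Dirichlet operators $-\Delta+\sigma\rho_\delta*\xi+c_\delta$ on $\Om$ converge in probability as $\delta\to0$, in the norm-resolvent sense and together with each eigenvalue. The limit $\cH_\sigma$ is self-adjoint, bounded below, and has compact resolvent.
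\end{theorem}

We fix such constants; another choice shifts $\cH_\sigma$ by a real number. For $\sigma=0$ we take $c_\delta=0$, so that $\cH_0$ is the Dirichlet Laplacian of $\Om$.

\section{Main results}\label{sec:main}

\begin{theorem}\label{main}
Assume \eqref{scaling}. There are deterministic numbers $\mu_a$, independent of $\Om$, such that
\[
\big(\xi_a,\ (A_a-\mu_a+i)^{-1}\big)\longrightarrow\big(\sigma\xi,\ (\cH_\sigma+i)^{-1}\big)\qquad(a\to0)
\]
in law in $H^{-2}_{\rm loc}(\R^3)\times\mathcal L(L^2(\Om))$, where the second factor carries the operator norm.
\end{theorem}

We write $\lambda_1\le\lambda_2\le\dots$ for eigenvalues counted with multiplicity.

\begin{corollary}[Spectral convergence]\label{cor}
For every $J\in\mathbb N$,
\[
\big(\lambda_j(A_a)-\mu_a\big)_{j\le J}\longrightarrow\big(\lambda_j(\cH_\sigma)\big)_{j\le J}\qquad\text{in law}.
\]
For every $t>0$, $e^{t\mu_a}e^{-tA_a}\to e^{-t\cH_\sigma}$ in law in the operator norm.
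\end{corollary}

The constant $\mu_a$ is defined implicitly, in \eqref{mudef}. To leading order it is the strange term.

\begin{prop}\label{size}
If in addition $an\to\infty$, then $\mu_a/(4\pi an)\to1$.
\end{prop}

For $\sigma=0$, Theorem \ref{main} says that the holes act as a constant whenever $n\ll a^{-2}$. This covers $n=a^{-\beta}$ for every $\beta<2$. The exponent $2$ is sharp, because for $\sigma>0$ the lowest eigenvalue of $\cH_\sigma$ is a non-degenerate random variable \cite{Lab}. In probabilistic terms, Corollary \ref{cor} says that the quenched survival probability of Brownian motion among hard traps, multiplied by $e^{t\mu_a}$, converges to the solution of the three-dimensional parabolic Anderson model.

\section{General results on the perforated torus}\label{sec:torus}
In Sections \ref{sec:torus}--\ref{sec:prob} we work on $\T=\R^3/\mathbb Z^3$ with $a$ small. The letters $C,c$ denote positive numerical constants, and $o(1)$ tends to zero with $a$, uniformly in the positions of the holes. Put
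\[
b=a^{3/4},\qquad R=a^{7/8},\qquad K=600,\qquad p=128,\qquad \bar u:=\rho_b*u .
\]
Note that $a/R=R/b=a^{1/8}$.

\subsection{The ground state}
A finite set $\eta\subset\T$ of centres is \emph{sparse} if no ball of radius $10b$ contains more than $K$ of its points. All arguments below work equally with $K+1$, so they also apply to $\eta\cup\{y\}$.

Let $\eta$ be sparse. Start with the balls $B_R(y)$, $y\in\eta$. Whenever the closed doubles of two balls meet, replace both by the smallest ball that contains them and is concentric with one of them. A ball formed from $j$ points has radius at most $6^jR$. Since $R\ll b$, the number $j$ never exceeds $K$. We end with balls $S_k$, centred at points of $\eta$, with radii in $[R,CR]$ and disjoint closed doubles $2S_k$. Their union $S$ satisfies
\begin{equation}\label{volume}
|S\cap B_r(x)|\le C(R/b)^3r^3\qquad(r\ge b).
\end{equation}

Let $H$ be the Dirichlet Laplacian on $\T$ minus the holes $\overline{B_a(y)}$, and let $\lambda$ be its lowest eigenvalue. There are at most $Cb^{-3}$ holes. A test function that rises from $0$ to $1$ between the distances $a$ and $2a$ from $\eta$ gives $\lambda\le Cab^{-3}$, so that
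\[
\lambda b^2\le Ca^{1/4}.
\]
Let $\cO$ be the component of the perforated torus containing $\T\setminus S$. The other components, which we call cavities, lie in $S$ and have spectrum above $cR^{-2}\gg\lambda$. Hence $\lambda$ is simple, with a bounded eigenfunction $\phi$ that is positive in $\cO$ and zero elsewhere. We normalise $\phi$ so that
\[
W:=\log\bar\phi\qquad\text{has mean zero.}
\]
The distribution $\nu:=\Delta\phi+\lambda\phi$ is a positive measure carried by the boundaries of the holes.

\begin{lemma}\label{ground}
Let $\eta$ be sparse and $\phi_*=\sup\phi$.
\begin{enumerate}[(i)]
\item $\phi_*\le(1+o(1))\sup\bar\phi$, and $\nu(\overline{B_a(y)})\le Ca\phi_*$ for all $y$.
\item $|\phi-\bar\phi|\le Ca^{1/8}\phi_*$ outside $S$.
\item If $y\in\eta$ has distance at least $R$ from all other centres, then
\[
\big|\nu(\overline{B_a(y)})-4\pi a\bar\phi(y)\big|\le Ca^{9/8}\phi_*.
\]
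\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Gamma_0=(4\pi|x|)^{-1}$ and $\Gamma_b=\Gamma_0-\rho_b*\Gamma_0$. By Newton's theorem, $\Gamma_b$ vanishes outside $B_b$, is non-negative, and satisfies $0\le\Gamma_0-\Gamma_b\le C/b$. Every distribution $u$ satisfies
\begin{equation}\label{rep}
u=\bar u+\Gamma_b*(-\Delta u).
\end{equation}
Thus $\phi=\bar\phi+\lambda\Gamma_b*\phi-\Gamma_b*\nu$, and the middle term is at most $Ca^{1/4}\phi_*$. This gives the first bound in (i). For the second, take a cutoff $\zeta\ge0$ on the scale $a$ that equals $1$ on the ball, and use $\int\zeta\,d\nu=\int\phi(\Delta\zeta+\lambda\zeta)$.

Outside $S$, at most $K$ holes contribute to $\Gamma_b*\nu$, each by at most $C\phi_*a/R$. This proves (ii). For (iii), average the identity for $\phi$ over $B_a(y)$, where $\phi=0$. The other holes contribute as in (ii), $|\nabla\bar\phi|\le C\phi_*/b$, and for $z\in\partial B_a(y)$ the average of $\Gamma_b(\cdot-z)$ is $(4\pi a)^{-1}+O(1/b)$.
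\end{proof}

For a function $Y$ on $\T$ put
\[
\mathbf Y(x,x')=\frac{Y(x)-Y(x')}{|x-x'|^{1/8}},\qquad [Y]=\sup|\mathbf Y|,\qquad \|Y\|_*=\|\mathbf Y\|_{L^p(\T\times\T)}.
\]
Then $\|Y\|_*\le[Y]$. Since $\frac18-\frac6p>\frac1{16}$, the fractional Sobolev embedding gives $\|Y\|_{C^{1/16}}\le C\|Y\|_*$ for $Y$ of mean zero. Let $\eps_0\le\frac1{10}$ be a numerical constant, small enough for Lemma \ref{holder} and \eqref{Tbound} below. Choose $\eps_1>0$ so that all members of
\[
\cK:=\big\{e^Y:\ \textstyle\int Y=0,\ \|Y\|_*\le2\eps_1\big\}
\]
satisfy $|e^Y-1|\le\eps_0$. The set $\cK$ is compact in $C(\T)$. We call $\eta$ \emph{good} if it is sparse and $\bar\phi\in\cK$. In that case Lemma \ref{ground} gives $\phi\le2$ everywhere and $\phi\ge\frac12$ outside $S$.

\subsection{Regularity above the scale $b$}
Let $\cV=\{u/\phi:u\in H^1_0(\cO)\}$. For $u=\phi v$ we have the ground state representation
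\[
\cE(u):=\int|\nabla u|^2-\lambda\int u^2=\int\phi^2|\nabla v|^2 ,
\]
first for $u\in C_0^\infty(\cO)$ and then by density. The space $\cV$ is stable under multiplication by Lipschitz functions. Since $\phi$ is bounded, it contains $H^1(\T)$.

\begin{lemma}\label{ext}
Let $\eta$ be good. For $v\in\cV$ there is $\tilde v\in H^1(\T)$, equal to $v$ outside $S$, with
\begin{equation}\label{extension}
\int_{B_r(x)}\Big(|\nabla\tilde v|^2+R^{-2}\phi^2|v-\tilde v|^2\Big)\le C\int_{B_{2r}(x)}\phi^2|\nabla v|^2\qquad(r\ge b).
\end{equation}
If $u\in H^1_0(\cO)$ is orthogonal to $\phi$, then
\begin{equation}\label{sobolev}
\|u\|_2\le C\cE(u)^{1/2},\qquad |\bar u|+b|\nabla\bar u|\le Cb^{-1/2}\cE(u)^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
Extend $v$ from each annulus $2S_k\setminus S_k$ to $S_k$, with the usual scale invariant bound on the gradient. The function $w=\phi(v-\tilde v)1_{S_k}$ belongs to $H_0^1(\cO)$ and is supported in $\overline{S_k}$. Therefore
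\[
(cR^{-2}-\lambda)\|w\|_2^2\le\cE(w)=\int_{S_k}\phi^2|\nabla(v-\tilde v)|^2\le C\int_{2S_k}\phi^2|\nabla v|^2.
\]
Summation over $k$ gives \eqref{extension}.

Now let $u=\phi v$, let $m$ be the mean of $\tilde v$, and write $u=m\phi+\phi(\tilde v-m)+\phi(v-\tilde v)$. The second term has $L^6$ norm at most $C\cE(u)^{1/2}$, by Sobolev's inequality. The third has $L^2$ norm at most $CR\,\cE(u)^{1/2}$. Orthogonality then gives $|m|\le C\cE(u)^{1/2}$. Hence $\|u\|_2\le C\cE(u)^{1/2}$ and $\|u\|_{L^1(B_b(x))}\le Cb^{5/2}\cE(u)^{1/2}$, which implies \eqref{sobolev}.
\end{proof}

Let $G$ be the inverse of $H-\lambda$ on the orthogonal complement of $\phi$ in $L^2(\cO)$, extended by zero to $L^2(\T)$. For good $\eta$, \eqref{sobolev} gives $\|G\|\le C$.

\begin{lemma}\label{holder}
If $\eta$ is good, then $\|\overline{Gf}/\bar\phi\|_{C^{1/2}}\le C\|f\|_2$.
\end{lemma}
\begin{proof}
We may assume $f\perp\phi$. Write $Gf=\phi v$, so that $\int\phi^2\nabla v\cdot\nabla\psi=\int\phi f\psi$ for all $\psi\in\cV$. Put
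\[
M^2=\sup\Big\{r^{-2}\int_{B_r(x)}\phi^2|\nabla v|^2:\ x\in\T,\ b\le r\le\tfrac1{10}\Big\}<\infty .
\]
We claim that $M\le C\|f\|_2$. Fix $x$ and $r$, let $\theta\in(0,1)$, and put $v_\theta=\rho_{\theta r}*\tilde v$. Testing with $\zeta^2(v-v_\theta(x))$, for a cutoff $\zeta$ between $B_r(x)$ and $B_{2r}(x)$, gives
\[
\int_{B_r(x)}\phi^2|\nabla v|^2\le Cr^{-2}\int_{B_{2r}(x)}\phi^2|v-v_\theta(x)|^2+Cr^2\|f\|_2^2 .
\]
Split $v-v_\theta(x)=(v-\tilde v)+(\tilde v-v_\theta)+(v_\theta-v_\theta(x))$. By \eqref{extension},
\begin{equation}\label{cacc}
r^{-2}\int_{B_r(x)}\phi^2|\nabla v|^2\le C\big((R/b)^2+\theta^2\big)M^2+Cr\|\nabla v_\theta\|_\infty^2+C\|f\|_2^2 .
\end{equation}
Next, $-\Delta\tilde v=\phi f+\operatorname{div}g$ on $\T$, where $g=\phi^2\nabla v-\nabla\tilde v$. Outside $S$ we have $|g|\le C(\eps_0+o(1))|\nabla v|$. On $S$ we use the Cauchy--Schwarz inequality, \eqref{volume} and \eqref{extension}. This gives
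\[
\int_{B_t(x')}|g|\le C(\eps_0+o(1))\,t^{5/2}M\qquad(x'\in\T,\ b\le t\le1).
\]
The Green function $\Gamma$ of $\T$ satisfies $|\nabla^j(\rho_{\theta r}*\Gamma)(z)|\le C(\theta r+|z|)^{-1-j}$ for $j=1,2$. Summing over a ball of radius $r$ and the dyadic annuli around it, we find
\[
\|\nabla v_\theta\|_\infty\le C(\theta r)^{-1/2}\|f\|_2+C\theta^{-3}(\eps_0+o(1))\,r^{-1/2}M .
\]
Insert this in \eqref{cacc} and take the supremum. If first $\theta$ and then $\eps_0$ are chosen small, the terms with $M$ can be absorbed, and the claim follows.

Let $m_{x,r}$ be the mean of $\tilde v$ on $B_r(x)$. By the claim, \eqref{extension} and Poincar\'e's inequality,
\[
\int_{B_r(x)}\big(|\tilde v-m_{x,r}|^2+\phi^2|v-m_{x,r}|^2\big)\le Cr^4\|f\|_2^2\qquad(r\ge b).
\]
Comparing dyadic radii yields $|m_{x,b}-m_{x',b}|\le C|x-x'|^{1/2}\|f\|_2$ for $|x-x'|\ge b$. Moreover,
\[
\overline{Gf}/\bar\phi-m_{x,b}=\overline{\phi(v-m_{x,b})}\big/\bar\phi .
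\]
At the point $x$ this function is at most $Cb^{1/2}\|f\|_2$ in modulus, and its gradient is at most $Cb^{-1/2}\|f\|_2$. This bounds the H\"older seminorm. The $L^2$ norm is bounded since $\|G\|\le C$.
\end{proof}

\subsection{Removing the holes from the weight}
For $\Phi\in\cK$ put $m_\Phi(g)=\int\Phi^2g/\int\Phi^2$, and define $v=T_\Phi g$ by
\[
-\operatorname{div}(\Phi^2\nabla v)=\Phi^2\big(g-m_\Phi(g)\big),\qquad m_\Phi(v)=0 .
\]
The operator $\nabla\Delta^{-1}\operatorname{div}$ is bounded on $L^6(\T)$, and $\nabla\Delta^{-1}$ maps $L^2$ to $L^6$. For small $\eps_0$, a Neumann series and the embedding $W^{1,6}\subset C^{1/2}$ therefore give
\begin{equation}\label{Tbound}
\|T_\Phi g\|_{C^{1/2}}\le C\|g\|_2,\qquad \|(T_\Phi-T_\Psi)g\|_{C^{1/2}}\le C\|\Phi-\Psi\|_\infty\|g\|_2 .
\end{equation}

Let $U$ be either $\T$ or the intersection of a Lipschitz domain with an open cube of side $\frac12$. A function in $H^1(\T)$ that vanishes a.e.\ outside $U$ then lies in $H^1_0(U)$. Let $L_{\Phi,U}$ be the operator in $L^2(U)$ with form $\int\Phi^2|\nabla(u/\Phi)|^2$ on $\Phi H^1_0(U)$. Its resolvent is compact. Writing the resolvent equation for $u/\Phi\in H^1_0(U)$ shows that
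\begin{equation}\label{Llip}
\|(L_{\Phi,U}+1)^{-1}-(L_{\Psi,U}+1)^{-1}\|\le C\|\Phi-\Psi\|_\infty .
\end{equation}
Let $H_U$ be the Dirichlet Laplacian on $U$ minus the holes.

\begin{lemma}\label{conv}
Uniformly over good $\eta$,
\begin{enumerate}[(i)]
\item $\|(H_U-\lambda+1)^{-1}-(L_{\bar\phi,U}+1)^{-1}\|=o(1)$ for each fixed $U$;
\item $\big[\,\overline{G(\bar\phi g)}/\bar\phi-T_{\bar\phi}g\,\big]\le o(1)\|g\|_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The cavities contribute $O(R^2)$ to the resolvent and can be ignored. Take sequences $a\to0$, good configurations $\eta$ and unit vectors $f_a\in L^2$. Passing to a subsequence, $\bar\phi\to\Phi$ uniformly and $f_a\rightharpoonup f$. By \eqref{Llip} and compactness, it suffices to show that
\[
\phi v_a:=(H_U-\lambda+1)^{-1}f_a\to(L_{\Phi,U}+1)^{-1}f\qquad\text{in }L^2.
\]
The integrals $\int\phi^2(|\nabla v_a|^2+v_a^2)$ are bounded. By Lemma \ref{ext}, a subsequence of $\tilde v_a$ converges weakly in $H^1$ and strongly in $L^2$ to some $v$. We have $|S|\to0$, and $\phi-\Phi\to0$ uniformly outside $S$. Hence $\phi v_a\to\Phi v$ and $\phi^2\nabla v_a\rightharpoonup\Phi^2\nabla v$ in $L^2$. In particular $v\in H^1_0(U)$. Testing the equation with $\phi\psi$, $\psi\in C_0^\infty(U)$, gives in the limit
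\[
\int\Phi^2(\nabla v\cdot\nabla\psi+v\psi)=\int\Phi f\psi,
\]
as required.

(ii) Both $H-\lambda$ and $L_{\bar\phi,\T}$ have a simple eigenvalue $0$ followed by a uniform gap. So (i) implies that their reduced resolvents are close, that is, $\|G(\bar\phi g)-\bar\phi\,T_{\bar\phi}g\|_2\le o(1)\|g\|_2$. The functions $\bar\phi\,T_{\bar\phi}g$ with $\|g\|_2\le1$ are equicontinuous, so mollification changes them by $o(1)$. Thus the difference in (ii) is $o(1)\|g\|_2$ in $L^2$. It is bounded by $C\|g\|_2$ in $C^{1/2}$, by Lemma \ref{holder} and \eqref{Tbound}. Interpolation finishes the proof.
\end{proof}

\section{The effect of one hole}\label{sec:one}
We compare $H$ with the Schr\"odinger operator
\[
\hat H=-\Delta+4\pi a\Big(\sum_{y\in\eta}\rho_\delta(\cdot-y)-n\Big)\qquad\text{on }\T .
\]
Let $\hat\lambda$ be its lowest eigenvalue and $e^{\hat W}$ its ground state, with $\int\hat W=0$. Note that $\hat W$ does not depend on $n$. For a functional $F$ of the configuration write
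\[
D_yF=F(\eta\cup\{y\})-F(\eta).
\]
The next result says that the two models respond to a new point in the same way.

\begin{prop}\label{response}
For $\kappa\in(0,1)$ there is $\delta_0(\kappa)>0$ with the following property. Let $\delta\le\delta_0(\kappa)$, let $a\le a_0(\kappa,\delta)$, and let $\eta$ be sparse. Then (i) and (ii) hold for $(W,\lambda)$, and also with $(\hat W,\hat\lambda)$ in its place.
\begin{enumerate}[(i)]
\item If $\|W\|_*\le2\eps_1$ for at least one of $\eta$ and $\eta\cup\{y\}$, then $[D_yW]\le Ca^{1/32}$.
\item If $\Phi=e^{W(\eta)}\in\cK$, then $|D_y\lambda|\le a^{1/2}$ for all $y$, and for all $g\in L^2(\T)$
\[
\Big[\int g(y)\frac{D_yW}{4\pi a}\,dy+T_\Phi g\Big]+\Big|\int g(y)\frac{D_y\lambda}{4\pi a}\,dy-m_\Phi(g)\Big|\le\kappa\|g\|_2 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
A superscript $+$ refers to $\eta\cup\{y\}$. Constants added to $W$ play no role, so ground states may be rescaled freely.

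\emph{Holes, part (i).} Let $\zeta$ vanish on $B_a(y)$ and equal $1$ outside $B_{2a}(y)$, with $0\le\zeta\le1$ and $|\nabla\zeta|\le C/a$. Then $\cE(\zeta\phi)\le Ca\phi_*^2$.

Suppose that $\eta$ is good. The test function $\zeta\phi$ shows that $0\le\tau:=D_y\lambda\le Ca$. Scale $\phi^+$ so that $w:=\phi-\phi^+$ is orthogonal to $\phi$. Then
\[
\cE(w)=\cE(\phi^+)=\tau\big(\|\phi\|_2^2+\|w\|_2^2\big).
\]
By \eqref{sobolev}, $\cE(w)\le Ca$, and with $h_y:=\bar w/\bar\phi$ we obtain
\begin{equation}\label{small}
\|w\|_2\le Ca^{1/2},\qquad |h_y|+b|\nabla h_y|\le Ca^{1/8}.
\end{equation}
Up to a constant, $D_yW=\log(1-h_y)$. Hence $[D_yW]\le Ca^{1/8}b^{-1/8}=Ca^{1/32}$.

Suppose instead that $\eta\cup\{y\}$ is good, and scale $\phi$ so that $\phi_*=1$. Let $u$ be the restriction of $\zeta\phi$ to $\cO^+$. Since $\lambda^+\ge\lambda$ and the cavities carry non-negative energy, $\cE^+(u)\le Ca$. Apply \eqref{sobolev} to the component of $u$ orthogonal to $\phi^+$. The function $\phi-u$ is bounded by $1$ and vanishes outside $S^+$. Using \eqref{volume}, we find a number $t$ with
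\[
|\bar\phi-t\bar\phi^+|+b|\nabla(\bar\phi-t\bar\phi^+)|\le Ca^{1/8}.
\]
Lemma \ref{ground}(i) forces $t\ge\frac12$, and the bound on $[D_yW]$ follows as before.

\emph{Holes, part (ii).} We keep the normalisation $w\perp\phi$. By \eqref{small} and Lemma \ref{ground}(i), $\phi^+\le C$. The restriction $\nu_y$ of $\nu^+$ to $\cO$ is carried by $\partial B_a(y)$ and has mass at most $Ca$. Since $\nu^+\in H^{-1}$ does not charge sets of capacity zero, the bilinear form of $\cE$ satisfies
\[
\cE(\phi^+,u)=\tau\langle\phi^+,u\rangle-\int u\,d\nu_y
\]
for every $u\in H^1_0(\cO)$ that is continuous in $\cO$. Taking $u=\phi$, and then $u=Gf$, gives
\begin{equation}\label{exact}
\tau\|\phi\|_2^2=\int\phi\,d\nu_y,\qquad \langle w,f\rangle=\int Gf\,d\nu_y+\tau\langle w,Gf\rangle .
\end{equation}
Call $y$ \emph{far} if $B_R(y)\cap S=\emptyset$. The other points $y$ lie in $\bigcup_k2S_k$, which has measure $o(1)$. For far $y$, Lemma \ref{ground}(iii) and \eqref{small} give
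\begin{equation}\label{mass}
\nu_y(\T)=4\pi a\big(\bar\phi(y)+o(1)\big).
\end{equation}
By Lemma \ref{ground}(ii) and \eqref{exact}, $\tau/(4\pi a)=\bar\phi(y)^2/\|\bar\phi\|_2^2+o(1)$ for far $y$. Since $\tau\le Ca$ for all $y$, this proves the assertion about $\lambda$.

Now fix $x,x'$ and put
\[
f=\frac{\rho_b(\cdot-x)}{\bar\phi(x)}-\frac{\rho_b(\cdot-x')}{\bar\phi(x')},\qquad u=Gf .
\]
Then $f\perp\phi$ and $\langle w,f\rangle=h_y(x)-h_y(x')$. Lemma \ref{holder} and duality bound $u$, and $f$ is estimated directly:
\begin{equation}\label{dual}
\|u\|_2+b^2\|f\|_2\le C|x-x'|^{1/2}.
\end{equation}
Define
\[
N(y)=b^{-3/2}\big(\|u\|_{L^2(B_{2b}(y))}+b^2\|f\|_{L^2(B_{2b}(y))}\big).
\]
By \eqref{dual}, $\|N\|_2\le C|x-x'|^{1/2}$. The balls of radius $3b$ concentric with the $S_k$ have bounded overlap. Therefore the $L^2$ norm of $N$ over $\bigcup_k2S_k$ is at most $C(R/b)^{3/2}|x-x'|^{1/2}$.

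Kato's inequality gives $-\Delta|u|\le\lambda|u|+|f|$ on $\T$. So \eqref{rep} and $\|\Gamma_b\|_2\le Cb^{1/2}$ yield $|u|\le CN(y)$ on $B_b(y)$. For far $y$ we have $-\Delta u=\lambda u+f$ in $B_R(y)$. The interior $H^2$ estimate and the embedding $H^2\subset C^{1/2}$ then bound the oscillation of $u$ on $\overline{B_a(y)}$ by $C(a/R)^{1/2}N(y)$. Together with \eqref{mass}, this shows that
\[
\int u\,d\nu_y-4\pi a\,\bar\phi(y)u(y)
\]
is $o(a)N(y)$ for far $y$, and $O(a)N(y)$ for all $y$. The last term in \eqref{exact} is at most $Ca^{3/2}|x-x'|^{1/2}$. Finally, by \eqref{small},
\[
D_yW(x)-D_yW(x')=-(1+o(1))\big(h_y(x)-h_y(x')\big).
\]
Altogether,
\[
\Big\|\frac{D_yW(x)-D_yW(x')}{4\pi a}+\bar\phi(y)u(y)\Big\|_{L^2(dy)}\le o(1)|x-x'|^{1/2}.
\]
Since $G$ is self-adjoint, $\int g\bar\phi u$ is the increment of $\overline{G(\bar\phi g)}/\bar\phi$ between $x'$ and $x$. Lemma \ref{conv}(ii) now gives the assertion about $W$.

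\emph{The smooth model.} Let $\Phi=e^{\hat W(\eta)}\in\cK$. Adding $y$ adds the potential $q=4\pi a\rho_\delta(\cdot-y)$, so $\tau=D_y\hat\lambda$ satisfies $|\tau|\le\|q\|_\infty\le Ca\delta^{-3}$. Write the new ground state as $\Phi(1-h)$ with $m_\Phi(h)=0$. The eigenvalue equation becomes
\[
h=T_\Phi\big((q-\tau)(1-h)\big),\qquad \tau=m_\Phi\big(q(1-h)\big).
\]
By \eqref{Tbound}, $\|h\|_{C^{1/2}}\le Ca\delta^{-3}$ for small $a$. This proves (i). Its other case follows in the same way, starting from $\eta\cup\{y\}$ and adding $-q$.

It also follows that $D_y\hat W=-T_\Phi q+O(a^2\delta^{-6})$ in the seminorm $[\,\cdot\,]$, and that $\tau=m_\Phi(q)+O(a^2\delta^{-6})$. So (ii) holds with error $O(a\delta^{-6})$ if $g$ is replaced by $\rho_\delta*g$ in $T_\Phi g$ and $m_\Phi(g)$. The maps $T_\Phi:L^2\to C^{1/8}$ and $m_\Phi$ are compact and depend norm continuously on $\Phi\in\cK$. Also, $\rho_\delta*g_\delta-g_\delta\rightharpoonup0$ for every bounded family $g_\delta$. Hence this replacement costs at most $\frac\kappa2\|g\|_2$ when $\delta\le\delta_0(\kappa)$.
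\end{proof}

\section{Comparison of the ground states}\label{sec:prob}
Let now $\eta$ be a Poisson process on $\T$ of intensity $n$, and put $s=4\pi a\sqrt n\le1$. We fix $\kappa\in(0,1)$ and $\delta\le\delta_0(\kappa)$. In this section $o(\cdot)$ and $O(\cdot)$ may depend on $\kappa$ and $\delta$, but are uniform in $n$. The constants $C$ remain numerical.

\begin{theorem}\label{local}
There is $\sigma_0>0$ such that, for $s\le\sigma_0$, one can find a number $m=m(a,n,\delta,\kappa)$ with the following property. With probability at least $1-Cs^p-o(1)$, the set $\eta$ is sparse and
\[
\|W\|_*\le\eps_1,\quad\|\hat W\|_*\le\eps_1,\quad\|W-\hat W\|_*\le\kappa,\quad|\lambda-\hat\lambda-m|\le\kappa .
\]
\end{theorem}

The point is that the failure probability $Cs^p$ does not depend on $\kappa$.

\subsection{A concentration estimate}
Let $F$ be a functional of $\eta$ with values in $\R$ or in $L^p(\T\times\T)$, and denote the corresponding norm by $\|\cdot\|$. Put
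\[
|DF|=\Big(n\int|D_yF|^2dy\Big)^{1/2},
\]
taken pointwise in $(x,x')$ in the second case. We call $F$ \emph{tame} if $\|F\|\le C$ and if
\[
\big\||DF|\big\|\le Cs+o(1),\qquad\sup_y\|D_yF\|=O(a^{1/32})
\]
whenever every ball of radius $10b$ contains fewer than $K$ points of $\eta$.

\begin{lemma}\label{conc}
If $F$ is tame, then $\E\|F-\E F\|^p\le Cs^p+o(1)$.
\end{lemma}
\begin{proof}
We use the Poincar\'e inequality $\operatorname{Var}X\le\E|DX|^2$ for square integrable Poisson functionals \cite[Th.~18.7]{LP}. Let $X$ be real and centred with $\E|X|^p<\infty$. Applied to $|X|^{p/2}$, the inequality gives
\[
\E|X|^p\le\big(\E|X|^{p/2}\big)^2+C\,\E\big(|X|^{p-2}|DX|^2\big)+Cn\,\E\int|D_yX|^pdy .
\]
By the inequalities of H\"older and Young, the first term on the right is at most $\frac14\E|X|^p+C(\E X^2)^{p/2}$. The second is at most $\frac14\E|X|^p+C\E|DX|^p$. Since $\E X^2\le\E|DX|^2$, we obtain, after integration in $(x,x')$ if necessary,
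\[
\E\|F-\E F\|^p\le C\,\E\big\||DF|\big\|^p+Cn\,\E\int\|D_yF\|^pdy .
\]
Some ball of radius $10b$ contains at least $K$ points with probability at most $Cb^{-3}(Cnb^3)^K\le Ca^{147}$. On this event both integrands are at most $Ca^{-p}$, by Jensen's inequality and $\|F\|\le C$. On its complement we use tameness and $na^{p/32}\le a^2$.
\end{proof}

\subsection{Proof of Theorem \ref{local}}
For sparse $\eta$ put
\[
Z=W-\hat W,\qquad M=(\|Z\|_*^p+\kappa^p)^{1/p}.
\]
We first collect bounds on derivatives. By Proposition \ref{response}(ii), \eqref{Tbound} and duality in $g$,
\begin{equation}\label{DW}
|D\mathbf W|\le Cs\qquad\text{if }\|W\|_*\le2\eps_1,
\end{equation}
uniformly in $(x,x')$, and likewise for $\hat W$. If both norms are at most $2\eps_1$, then $\|e^W-e^{\hat W}\|_\infty\le C\|Z\|_*$. Subtracting the two responses gives
\begin{equation}\label{DZ}
|D\mathbf Z|+|D(\lambda-\hat\lambda)|\le CsM .
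\end{equation}
For $Y\in\{W,\hat W,Z\}$ we have
\[
\big|D_y\|Y\|_*^p\big|\le C\iint|\mathbf Y|^{p-1}|D_y\mathbf Y|+C[D_yY]^p .
\]
Take the norm in $L^2(n\,dy)$, using Minkowski's inequality for the first term and Proposition \ref{response}(i) for the second. Since $\sqrt n\,a^{p/32}\to0$ and $M\ge\kappa$, we find under the same conditions that
\begin{equation}\label{DM}
\big|D\|W\|_*^p\big|\le Cs+o(1),\qquad |DM|\le CsM+o(1),
\end{equation}
and likewise for $\hat W$.

Let $\psi$ equal $1$ on $[0,\frac12]$, vanish on $[1,\infty)$, and be affine in between. Define
\[
\chi=\psi(\|W\|_*/\eps_1),\qquad\chi_1=\psi(2\|W\|_*/\eps_1),\qquad\hat\chi=\psi(\|\hat W\|_*/\eps_1)
\]
for sparse $\eta$. For other $\eta$ these cutoffs, and all products containing them, are set to zero. They are Lipschitz functions of $\|W\|_*^p$ or $\|\hat W\|_*^p$. If $\|W(\eta)\|_*>2\eps_1$, then Proposition \ref{response}(i) shows that $\chi$ and $\chi_1$ vanish both at $\eta$ and at $\eta\cup\{y\}$. The same holds for $\hat\chi$. So derivatives of the products below need only be estimated where \eqref{DW}--\eqref{DM} apply. Their tameness follows from these bounds, Proposition \ref{response}(i) and the rule
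\[
D_y(F_1F_2)=F_1D_yF_2+F_2D_yF_1+D_yF_1\,D_yF_2 .
\]

\emph{Step 1: both ground states are nearly flat.} The functionals $\chi\mathbf W$ and $\chi_1$ are tame. By translation invariance, $\E(\chi W(x))$ does not depend on $x$, so $\E(\chi\mathbf W)=0$. Lemma \ref{conc} gives $\E\|\chi\mathbf W\|^p\le Cs^p+o(1)$. Where $0<\chi_1<1$ we have $\chi=1$ and $\|W\|_*\ge\eps_1/4$. Hence
\[
\mathbb P(0<\chi_1<1)\le Cs^p+o(1).
\]
Lemma \ref{conc} also gives
\[
\mathbb P\big(|\chi_1-\E\chi_1|\ge\tfrac13\big)\le Cs^p+o(1).
\]
If $\sigma_0$ and $a$ are small, these two bounds exclude $\E\chi_1\in[\frac13,\frac23]$ for every intensity with $s\le\sigma_0$. For fixed $a$, $\E\chi_1$ is continuous in $n$ and equals $1$ at $n=0$. Therefore $\E\chi_1>\frac23$, and the second bound yields $\mathbb P(\chi_1=0)\le Cs^p+o(1)$. The same argument applies to $\hat W$. Thus $\chi=\hat\chi=1$ with probability at least $1-Cs^p-o(1)$.

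\emph{Step 2: the ground states are close.} The functional $F=\chi\hat\chi\,\mathbf Z/M$ has norm at most $1$. It is tame, because the factor $M$ in \eqref{DZ} and \eqref{DM} cancels against the denominator. Again $\E F=0$ by translation invariance, so $\E\|F\|^p\le Cs^p+o(1)$. If $\chi=\hat\chi=1$ and $\|Z\|_*>\kappa$, then $\|F\|^p\ge\frac12$. This event therefore has probability at most $Cs^p+o(1)$.

\emph{Step 3: the eigenvalues differ by a constant.} Let $\vartheta(t)=\max(-1,\min(t,1))$ and
\[
F_m=\chi\hat\chi\,\psi\Big(\frac M{4\kappa}\Big)\,\vartheta\Big(\frac{\lambda-\hat\lambda-m}{\kappa}\Big).
\]
Since $D_yM=o(1)$, derivatives of $F_m$ vanish unless $M\le8\kappa$. By \eqref{DZ} and \eqref{DM}, $F_m$ is therefore tame, uniformly in $m$. The mean $\E F_m$ is continuous in $m$ and has opposite signs in the limits $m\to\pm\infty$. Choose $m$ with $\E F_m=0$. Lemma \ref{conc} shows that $|F_m|=1$ with probability at most $Cs^p+o(1)$. On the event of Steps 1 and 2 all three cutoffs equal $1$, and then $|F_m|<1$ means $|\lambda-\hat\lambda-m|<\kappa$. \qed

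\section{Norm-resolvent convergence}\label{sec:norm}
We return to $\Om\subset\R^3$. The idea is to cover $\Om$ by cubes of small side $\ell$. After rescaling, the noise in each has strength $\sigma\sqrt\ell$, so Theorem \ref{local} applies.

Partition $\R^3$ into cubes $q_k$ of side $\ell/4$. Let $Q_k$ be the concentric open cubes of side $\ell/2$. We keep only those $k$ for which $q_k$ meets a fixed cube $Q\supset\Om$. Let $A$ be the Dirichlet realisation of $-\Delta+V$, with $V$ bounded, on $\Om$ or on $\Om_a^{\mathrm p}$. Let $A_k$ be its Dirichlet restriction to $Q_k$.

\begin{lemma}\label{glue}
If $A_k\ge-M_0$ for all $k$, with $M_0\ge1$, then $A\ge-M_1:=-M_0-C\ell^{-2}$. For $M\ge2M_1+4$,
\[
\Big\|(A+M)^{-1}-\sum_k(A_k+M)^{-1}1_{q_k}\Big\|\le C_{\ell,Q}\,e^{-\ell\sqrt M/40}.
\]
\end{lemma}
\begin{proof}
The lower bound is the IMS localisation formula. Let $\mathfrak a\ge M/2$ be the form of $A+M$. Let $f$ be real and supported in $q_k$, and put $u=(A+M)^{-1}f$ and $u_k=(A_k+M)^{-1}f$. For Lipschitz $\zeta$ we have
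\[
\mathfrak a(\zeta u)=\langle f,\zeta^2u\rangle+\int|\nabla\zeta|^2u^2 .
\]
Taking $\zeta=e^{g}$ with $g=\frac12\sqrt M\dist(\cdot,q_k)$ gives $\|e^gu\|_2\le4\|f\|_2/M$. Now let $\zeta$ be a cutoff supported in $Q_k$ and equal to $1$ within distance $\ell/20$ of $q_k$. The function $u_k$ is the $\mathfrak a$-orthogonal projection of $u$ onto the form domain of $A_k$. Hence
\[
\tfrac M2\|u-u_k\|_2^2\le\mathfrak a\big((1-\zeta)u\big)=\int|\nabla\zeta|^2u^2\le C\ell^{-2}e^{-\ell\sqrt M/20}\|f\|_2^2 .
\]
Summation over $k$ concludes the proof.
\end{proof}

We shall also use the identity
\begin{equation}\label{shift}
r(z)-\hat r(z)=\big(1+(z-z_0)r(z)\big)\big(r(z_0)-\hat r(z_0)\big)\big(1+(z-z_0)\hat r(z)\big).
\end{equation}
It holds for any two resolvents $r(z)=(A-z)^{-1}$ and $\hat r(z)=(\hat A-z)^{-1}$, also after extension by zero. Denote by $\hat A_a$ the Dirichlet operator $-\Delta+\rho_\delta*\xi_a$ on $\Om$.

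\begin{prop}\label{approx}
Given a cube $Q$ and $\eps\in(0,\frac14)$, there are $\delta<\eps$, $M>1/\eps$ and numbers $\mu_a^\eps$ with the following property. For every Lipschitz domain $\Om\subset Q$ and all sufficiently small $a$, with probability at least $1-\eps$ the operators $A_a-\mu_a^\eps$ and $\hat A_a+c_\delta$ are bounded below by $-M/2$, and
\begin{equation}\label{close}
\big\|(A_a-\mu_a^\eps+M)^{-1}-(\hat A_a+c_\delta+M)^{-1}\big\|\le\eps M^{-2}.
\end{equation}
\end{prop}
\begin{proof}
We choose the parameters in the order $\ell$, $M_0$, $M$, $\kappa$, $\delta$, and then let $a\to0$.

Identify the cube of side $\ell$ concentric with $q_k$ with a torus, and let the points of $\eta_a$ in it be the centres. If $a,\delta<\ell/4$, this changes neither the holes nor the potential in $Q_k$. Let $\lambda_k$ and $\hat\lambda_k$ be the lowest eigenvalues of the two models on this torus. The dilation $x\mapsto x/\ell$ replaces $(a,n,\delta)$ by $(a/\ell,n\ell^3,\delta/\ell)$ and multiplies both operators by $\ell^2$. The new value of $s$ tends to $\sigma\sqrt\ell$. There are $O(\ell^{-3})$ cubes, and $p/2>3$. So we can fix $\ell$ such that the event of Theorem \ref{local} holds on all tori with probability at least $1-\eps/3-o(1)$, for any $\kappa$ and any $\delta/\ell\le\delta_0(\kappa)$. The number $m$ is the same for all tori. Put
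\[
\mu_a^\eps=\ell^{-2}m-c_\delta .
\]

Let $Q'$ be a cube containing all $Q_k$. By Theorem \ref{AH} and the convergence of $\xi_a$, there is $M_0$ with the following property. For every small $\delta$, and then for small $a$, the Dirichlet operator $-\Delta+\rho_\delta*\xi_a+c_\delta$ on $Q'$ is bounded below by $-M_0$ with probability at least $1-\eps/3$. From now on we work on the intersection of these events.

Cutting off the nearly flat ground state of the smooth model inside $Q_k$ gives a test function on $Q'$. It shows that $\hat\lambda_k+c_\delta\ge-M_0-C\ell^{-2}$. Moreover,
\begin{equation}\label{centre}
\big|(\lambda_k-\mu_a^\eps)-(\hat\lambda_k+c_\delta)\big|\le\kappa\ell^{-2}.
\end{equation}
Thus the restrictions to $Q_k$ of $A_a-\mu_a^\eps$ and $\hat A_a+c_\delta$ are all bounded below by $-M_0-C\ell^{-2}$. Choose $M>1/\eps$ so large that Lemma \ref{glue} applies to both operators, with error at most $\frac14\eps M^{-2}$, and that
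\[
t_k:=\hat\lambda_k+c_\delta+M\ge2\ell^{-2}.
\]

Let $A_{a,k}$ and $\hat A_{a,k}$ be the restrictions of $A_a$ and $\hat A_a$ to $Q_k$. In the dilated variables, $\hat A_{a,k}-\hat\lambda_k$ is exactly $L_{\Psi,U}$, where $\Psi=e^{\hat W}$ and $U$ is the image of $\Om\cap Q_k$. By Lemma \ref{conv}(i), \eqref{Llip} and $\|W-\hat W\|_*\le\kappa$,
\[
\big\|(A_{a,k}-\lambda_k+t)^{-1}-(\hat A_{a,k}-\hat\lambda_k+t)^{-1}\big\|\le C\ell^2\kappa+o(1)
\]
for $t=\ell^{-2}$. This extends to all $t\ge\ell^{-2}$ by \eqref{shift}, whose outer factors then have norm at most $1$. Taking $t=t_k$ and using \eqref{centre}, we get
\[
\big\|(A_{a,k}-\mu_a^\eps+M)^{-1}-(\hat A_{a,k}+c_\delta+M)^{-1}\big\|\le C\ell^2\kappa+o(1).
\]
Sum over $k$ and apply Lemma \ref{glue}. If $\kappa$ is chosen small, and then $\delta$, this gives \eqref{close} for small $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
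Let $Q$ contain $\Om$ and $\Om_1=(0,1)^3$. On the event of Proposition \ref{approx}, \eqref{shift} gives
\begin{equation}\label{atI}
\big\|(A_a-\mu_a^\eps+i)^{-1}-(\hat A_a+c_\delta+i)^{-1}\big\|\le9\eps .
\end{equation}
The min--max principle, applied to \eqref{close}, gives
\begin{equation}\label{eig}
\big|\lambda_j(A_a)-\mu_a^\eps-\lambda_j(\hat A_a+c_\delta)\big|\le8\eps\qquad\text{if }\lambda_j(\hat A_a+c_\delta)\le M .
\end{equation}
For fixed $\delta$, the resolvent and the eigenvalues of $\hat A_a$ are continuous functions of $\xi_a\in H^{-2}_{\rm loc}$. As $a\to0$ they converge in law, jointly with $\xi_a$, to those of $-\Delta+\sigma\rho_\delta*\xi$. As $\eps\to0$ we have $\delta\to0$ and $M\to\infty$, and Theorem \ref{AH} applies. This proves the asserted convergence, and that of the eigenvalues, with $\mu_a^\eps$ in place of $\mu_a$, in the iterated limit $a\to0$, $\eps\to0$.

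It remains to remove the dependence on $\eps$ and $Q$. Let $\Lambda_a$ and $\Lambda$ be the lowest eigenvalues of $A_a$ and $\cH_\sigma$ for the domain $\Om_1$, with $\Lambda_a=\infty$ if the holes cover $\Om_1$. Define $\mu_a$ by
\begin{equation}\label{mudef}
\E\arctan(\Lambda_a-\mu_a)=\E\arctan\Lambda .
\end{equation}
For each real $t$, $\E\arctan(\Lambda_a-\mu_a^\eps-t)$ tends to $\E\arctan(\Lambda-t)$ in the iterated limit. Both are continuous and strictly decreasing in $t$. Hence \eqref{mudef} has a unique solution for small $a$, and
\begin{equation}\label{mueps}
\lim_{\eps\to0}\,\limsup_{a\to0}|\mu_a-\mu_a^\eps|=0 .
\end{equation}
So $\mu_a^\eps$ may be replaced by $\mu_a$, which does not depend on $\Om$.
\end{proof}

\section{Spectral convergence}\label{sec:spec}

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{atI}, \eqref{eig} and \eqref{mueps}, the first $J$ eigenvalues of $A_a-\mu_a$ converge in law jointly with the resolvent. In particular, the lowest eigenvalues are tight. On self-adjoint operators with a common lower bound, $e^{-tA}$ is a norm continuous function of $(A+i)^{-1}$. This gives the convergence of the semigroups.
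\end{proof}

\begin{proof}[Proof of Proposition \ref{size}]
Consider first the unit torus, with $\eta$ good and $n\to\infty$. Integrating $\nu=\Delta\phi+\lambda\phi$ gives $\lambda\int\bar\phi=\nu(\T)$. The expected number of centres within distance $R$ of another centre is $O(n^2R^3)=o(n)$. By Lemma \ref{ground}(i) and (iii),
\[
\nu(\T)=4\pi a\Big(\sum_{y\in\eta}\bar\phi(y)+o(n)\Big)\qquad\text{in probability.}
\]
The law of large numbers holds uniformly over the compact set $\cK$, so the sum equals $n\int\bar\phi+o(n)$. Thus $\lambda=4\pi an(1+o(1))$ in probability, on the event that $\eta$ is good.

Now fix $\eps$ and one of the tori in the proof of Proposition \ref{approx}. By scaling, $\lambda_k=4\pi an(1+o(1))$ in probability on the event used there. The variables $\hat\lambda_k$ are tight because $\delta$ is fixed. Hence \eqref{centre} gives $\mu_a^\eps=4\pi an(1+o(1))+O(1)$. The claim follows from \eqref{mueps} and $an\to\infty$.
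\end{proof}

\section{Conclusion}
For random spherical holes in three dimensions, a constant strange term describes the bottom of the spectrum as long as $a^2n\to0$. When $a^2n$ has a positive limit, the holes produce white noise, and the perforated Laplacian converges to the Anderson Hamiltonian in the norm-resolvent sense.

Two questions remain. First, we have identified $\mu_a$ only to leading order. For $4\pi a\sqrt n=\sigma$, a formal computation with pairs of holes suggests
\[
\mu_a=4\pi an-\frac{\sigma^4}{16\pi^2}\log\frac1a+O(1),
\]
but we have not proved this. Second, it would be interesting to treat random holes in the graph-like domains of \cite{Ros}. There one expects white noise on the edges and Gaussian coupling constants at the vertices.

\end{document}
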